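# Maximal Radon transforms along Lipschitz vector fields: Zygmund's conjecture for all $p>1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the maximal operator
$$\mathcal M_vf(x)=\sup_{0<\delta\le a/\mathrm{Lip}(v)}\int_{-1}^1|f(x+\delta t\,v(x))|\,dt,$$
where $v$ is a Lipschitz vector field on $\mathbb R^2$ and $a>0$ is an absolute constant. We prove that $\mathcal M_v$ is bounded on $L^p$ for every $1<p\le\infty$, with a bound depending only on $p$. Averages along $v$ therefore differentiate $L^p_{\rm loc}$ for every $p>1$. The same holds for the multi-parameter operator formed from several Lipschitz fields. For real analytic fields, local versions of these bounds are due to Bourgain and to Stein and Street.

## 1. Introduction

This paper concerns maximal operators of the form
$$\mathcal Mf(x)=\sup_{0<\delta_1,\dots,\delta_\nu\le a}\int_{[-1,1]^\nu}|f(\gamma_{\delta_1t_1,\dots,\delta_\nu t_\nu}(x))|\,dt. \tag{1.1}$$
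Stein and Street [SS] showed that (1.1) is locally bounded on $L^p$, $1<p\le\infty$, whenever $\gamma$ is real analytic and $\gamma_0(x)\equiv x$. They assume no curvature. Analyticity supplies a finite type condition in its place.

The basic example is $\gamma_t(x)=x+tv(x)$ in the plane. Zygmund conjectured that here a Lipschitz condition on $v$ is enough for almost everywhere differentiation. The question is usually posed for $L^2$. Besicovitch sets show that no Hölder condition of order less than one suffices (see [LL2]). A Lipschitz field, or even a $C^\infty$ field, need not satisfy any finite type condition, so the methods of [SS] do not apply.

We prove the maximal inequality for every Lipschitz field and every $p>1$. Thus, for planar $\gamma$ which are linear in $t$, the maximal theorem of [SS] holds in its whole range of exponents with one derivative in place of analyticity, and with uniform bounds.

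The proof works with the adjoint operator. If the theorem fails, some superposition $\Phi$ of line segments has height $\Lambda\gg1$ on a set of relative measure $\Lambda^{-O(1)}$. We decompose $\Phi$ in the vertical frequency and show three things.

1. At each frequency the segments can be grouped into nearly parallel bundles. The total oscillation of the bundles, summed over all frequencies, loses only powers of $\log\Lambda$ (Sections 7 and 8). So $\Phi$ can reach height $\Lambda$ only if, at some frequencies, the bundles oscillate in phase.
2. Outside a set smaller than any power of $1/\Lambda$, bundles oscillate in phase only if their slopes branch at few angular scales (Section 9).
3. For a Lipschitz field, slopes which branch at few angular scales carry total mass $\Lambda^{o(1)}$ (Section 6).

## 2. A motivating special case

This section illustrates the second and third points. It is not used later.

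Consider $2^n$ plane waves $e^{i(z-bt)}$ with slopes $b=\sum_i\epsilon_i\theta_i$, $\epsilon_i\in\{0,1\}$. Their sum has modulus
$$\prod_{i=1}^n|1+e^{-i\theta_it}|.$$
If $\theta_i=2^i$, the slopes form an arithmetic progression. The modulus is then comparable to $2^n$ for a proportion about $2^{-n}$ of all $t$, which is only a power of the number of waves. If instead the $\theta_i$ are widely separated, the factors are nearly independent. The modulus can exceed $2^nn^{-C}$ only if nearly all factors are very close to $2$, and this has probability about $e^{-cn\log n}$.

Now follow one line, and record the proportion of a shrinking interval on which the field makes a given angle with that line. This proportion is a martingale. The Lipschitz condition says that these are, up to a small relative error, the angles at which segments of the field cross the line. A martingale rarely moves its mass many times, so a long progression of slopes rarely becomes popular one slope after another. Hence a large pile of segments requires many angular scales, and then the waves are rarely in phase.

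## 3. Results

**Theorem 3.1.** *There is an absolute constant $a>0$ such that, for every Lipschitz $v:\mathbb R^2\to\mathbb R^2$ and every $1<p\le\infty$,*
$$\|\mathcal M_vf\|_{L^p(\mathbb R^2)}\le C_p\|f\|_{L^p(\mathbb R^2)}.$$

The field need not have unit length, and it may vanish. The usual density argument gives the differentiation theorem.

**Corollary 3.2.** *If $v$ is Lipschitz and $f\in L^p_{\rm loc}(\mathbb R^2)$ for some $p>1$, then*
$$\lim_{\delta\to0}\frac1{2\delta}\int_{-\delta}^\delta f(x+tv(x))\,dt=f(x)\quad\text{a.e.}$$

**Corollary 3.3.** *Let $\gamma_t(x)=x+\sum_{i=1}^\nu t_iv_i(x)$ on $\mathbb R^2$, with $\mathrm{Lip}(v_i)\le1$. For $a$ small depending only on $\nu$, the operator (1.1) is bounded on $L^p$, $1<p\le\infty$, with norm depending only on $p$ and $\nu$.*

*Proof.* Fix $x$ and $\delta$. By symmetry, suppose that $\delta_1v_1(x)$ is the longest of the $\delta_iv_i(x)$ and has slope at most $1$ in absolute value. Then $\delta_iv_i=c_i\delta_1v_1+h_i(0,1)$ with $|c_i|\le2$. Integrating first in $t_1$, we bound the average by $C_\nu\mathcal M_{v_1}(Mf)(x)$, where $M$ is the Hardy–Littlewood operator in the second variable. ∎

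## 4. Past work

Bourgain [Bo] proved the local $L^2$ bound for real analytic fields. Stein and Street [SS] obtained all $p>1$ for general analytic $\gamma$, building on the finite type theory of [CNSW]. Certain fields of infinite type are treated in [CSWW], and Zhang [Zh] weakened Bourgain's sublevel set condition to a logarithmic one. We know of no published bound for $\mathcal M_v$, for any finite $p$, which covers all Lipschitz or all $C^\infty$ fields.

More is known about the Hilbert transform along $v$. Lacey and Li proved estimates on a single frequency annulus [LL1], and a weak $L^2$ bound for rectangles on which the field has a popular direction [LL2]. Fields of one variable are treated in [Ba, BT], and the reduction to one frequency band in [DGTZ]. The $L^2$ bound for Lipschitz fields, conjectured by Stein, was recently proved by OpenAI [OA]. That theorem does not assert a maximal inequality for the averages.

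The closest precedent for our argument is [OA]. It also counts significant directions and iterates a gain from averaging phases along nested angular intervals. Propositions 6.2 and 9.1 play the corresponding roles here, with different statements and proofs. We use no result of [OA].

Several other ideas are borrowed. Popularity, the selection in Lemma 6.3, and the stopping argument in Lemma 7.1 are adapted from [LL2], which builds on [CF, St]. The score in Section 6 is a variant of Fefferman's mass [Fe]. The random shift in Section 8 follows [NTV]. Lemma 9.2 is a good-$\lambda$ argument in the manner of [CWW].

## 5. A more general maximal function

Let $u$ be a bounded Borel function on $[0,1)\times\mathbb R$ with
$$|u(\tau,z)-u(\tau,z')|\le\varepsilon|z-z'|,\qquad\varepsilon\le1/100.$$
No regularity in $\tau$ is assumed. For $x=(\tau_x,z_x)$ put $\ell_x(t)=z_x+(t-\tau_x)u(x)$, and define
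$$\widetilde{\mathcal M}f(x)=\sup_{I\ni\tau_x}\frac1{|I|}\int_I|f(t,\ell_x(t))|\,dt,$$
where $I$ runs over dyadic subintervals of $[0,1)$.

**Theorem 5.1.** *$\widetilde{\mathcal M}$ is bounded on $L^p$, $1<p\le\infty$, with norm depending only on $p$.*

*Proof of Theorem 3.1 given Theorem 5.1.* Normalize $\mathrm{Lip}(v)=1$. Consider the set where $2^i\le|v|<2^{i+1}$ and the slope of $v$ is at most $1$ in absolute value. There the slope has Lipschitz constant $O(2^{-i})$. Extend it to a bounded function $u$ with the same constant. Segments starting in this set have length $O(a2^i)$ and stay where $|v|\approx2^i$.

Dilate so that $\varepsilon=1/100$. Every short interval lies in a dyadic interval of comparable length, or in such an interval translated by $1/3$. So Theorem 5.1 applies on unit strips. Sum $p$th powers over the strips and over $i$, and then exchange the coordinates. ∎

The rest of the paper proves Theorem 5.1. Besides standard maximal and Littlewood–Paley theory, we use two facts about martingales.

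* **(G)** (Garsia [Ga].) Suppose $D_i\ge0$ are adapted and $\mathbb E[\sum_{i\ge j}D_i\mid\mathcal F_j]\le\mathbb E[H\mid\mathcal F_j]$ for all $j$. Then $D=\sum D_i$ satisfies $\int_{D>\lambda}(D-\lambda)\le\int_{D>\lambda}H$. In particular $\|D\|_{q,\infty}\lesssim\|H\|_{q,\infty}$ for $q>1$, and $D/H$ has exponential tails if $H$ is constant.
* **(F)** (Freedman [Fr].) Let $0\le X_i\le1$ be adapted, $X=\sum X_i$, and $\hat X=\sum\mathbb E[X_i\mid\mathcal F_{i-1}]$. Then $\mathbb P(X\ge a,\hat X\le b)\le(eb/a)^a$ and $\mathbb P(X\le a,\hat X\ge b)\le e^{a-b/2}$.

### 5.1. An extremal configuration

Fix $1<p<2$ and let $q=p'$. Restrict $\widetilde{\mathcal M}$ to finitely many generations of intervals. Let $B<\infty$ be the least constant such that
$$\alpha|F|\le B|E|^{1/p}|F|^{1/q}$$
whenever $E,F$ are bounded and $\widetilde{\mathcal M}1_E>\alpha$ on $F$. By interpolation, it suffices to bound $B$ in terms of $p$. We assume that $B$ is very large and derive a contradiction.

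Take $E,F,\alpha$ attaining at least $B/2$, and put $\Lambda=\alpha|F|/|E|$. Then $|F|\ge|E|$ and $\Lambda\approx B(|F|/|E|)^{1/q}$. Fix powers of two
$$n\approx\log\Lambda,\qquad\delta_0\approx\Lambda^{-10^3q},\qquad K\approx\Lambda^{10^6q},$$
with $K^{1/10}$ also a power of two. Implicit constants, and exponents in $\Lambda^C$, may depend on $p$. We write $A\lessapprox A'$ for $A\lesssim n^CA'$ with $C$ absolute.

For $x\in F$ choose an interval $I(x)$, of length $2^{-k(x)}$, on which the average of $1_E$ exceeds $\alpha$. Define measures on $F$ by
$$d\sigma_t(x)=1_{I(x)}(t)\,|I(x)|^{-1}dx.$$
Let $\pi_t$ denote push-forward by $x\mapsto\ell_x(t)$, and let $\Phi(t,\cdot)$ be the density of $\pi_t\sigma_t$. Then $\|\Phi\|_1=|F|$, and by duality $\|\Phi\|_{q,\infty}\lesssim B|F|^{1/q}$. The same holds for subsets of $F$.

Each generation contributes at most $2$ to $\Phi$. So the $x$ with $|I(x)|>K^{-200}$ have measure $O(n|F|/\Lambda)$, and we discard them. Pass to a dyadic strip of width $K^{-100}$ in which $|F|/|E|$ is at least half its original value, and shrink $F$ to get equality. Dilate the two variables separately. We may now assume
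$$\varepsilon\le K^{-100},\qquad|I(x)|\le K^{-100},\qquad|F|=1.$$
In Lemma 6.3 we replace $F$ by a subset of comparable measure. After that,
$$\int_E\Phi\gtrsim\Lambda|E|,\qquad\|\Phi\|_{q,\infty}\lesssim\Lambda|E|^{1/q},\qquad\|\Phi\|_2\lesssim\Lambda,\qquad\Lambda^{-q}\lesssim|E|\lesssim1.\tag{5.1}$$
We will show that $\int_E\Phi=o(\Lambda|E|)$ as $\Lambda\to\infty$. A function is *negligible* if it is a sum of boundedly many functions, each of norm $O(\Lambda^{-10q})$ in some $L^r$, $1\le r\le2$.

### 5.2. Lines

Identify the line $\ell(t)=a+bt$ with the point $(a,b)$, and use the supremum norm. Write $b_x$ for the slope of $\ell_x$. For fixed $\tau$, the lines $\ell_{(\tau,z)}$ form a graph $b=u_\tau(a)$ with Lipschitz constant at most $2\varepsilon$. Put $\theta_\tau(\ell)=u_\tau(a)-b$. Then
$$\theta_{\tau_x}(\ell_x)=0,\qquad|\theta_\tau(\ell)-\theta_\tau(\ell')+b-b'|\le2\varepsilon|a-a'|.\tag{5.2}$$
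Let $\mu_I(V)=|V\cap I|/|I|$ and $\mu_I(\ell,\rho)=\mu_I\{\tau:|\theta_\tau(\ell)|\le\rho\}$. When $t$ is understood, $I_j$ is the dyadic interval of generation $j$ containing $t$, and $\mu_j=\mu_{I_j}$. Thus $\mu_j(V)$ is a martingale in $t$. The letter $M$ always denotes the Hardy–Littlewood operator in $z$. All choices depending on $x$ are made measurably.

## 6. Popular directions

### 6.1. Events along a line

Fix a level $\gamma>0$. A set $V$ is *on* at generation $j$ if, for some $i\le j$, we have $\mu_i(V)\ge\gamma$ and $\mu_{i'}(V)\ge\gamma/2$ for $i\le i'\le j$. It *turns on* at $j$ if it is on at $j$ and not at $j-1$. Given $I_j$, the expected number of later generations at which $V$ turns on is $O(\mu_j(V)/\gamma)$. This follows from the maximal inequality, since each return from below $\gamma/2$ has probability at most $1/2$.

For a dyadic square $Q$ of side $s$ in the space of lines, let
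$$V(Q)=\{\tau:|\theta_\tau(\text{center of }Q)|\le10s\}.$$
We say that $Q$ is on when $V(Q)$ is. The *test sets* of a line $\ell$ are:

* the sets $V(Q)$, where the center of $Q$ differs from $\ell$ by $40s\le|\Delta b|\le3000s$ and $|\Delta a|\le5000s$; these have *radius* $4000s$;
* the annuli $\{\rho/2<|\theta_\tau(\ell)|\le\rho\}$ with $\rho$ dyadic; these have radius $\rho$.

By (5.2), a test set of radius $\rho$ lies in $\{\rho/200\le|\theta_\tau(\ell)|\le\rho\}$. So the test sets have bounded overlap.

Let $I\ni t$ have generation $k$. An *event* for $(\ell,I)$ is a pair $(V,j)$, with $V$ a test set, such that $V$ turns on at $j>k$, or $j=k$ and $V$ is on. The event is *capped by $\beta$* if $\mu_i(\ell,\rho)\le\beta$ for $k\le i\le j$, where $\rho$ is the radius of $V$.

Put $m=\lceil\log^2n\rceil$, and let $C_\sharp$ be a large constant. A *burst sequence* of length $S$ for $(\ell,I)$ consists of finite ranges $\Sigma_1<\dots<\Sigma_S$ of generations at least $k$, dyadic radii $\rho_i$, and dyadic numbers $e^{-2n\log n}\le\beta_1\le\dots\le\beta_S\le1$, such that
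$$\mu_j(\ell,\rho_i)\le\beta_i\quad(\min\Sigma_1\le j\le\max\Sigma_i),\qquad\sum_\omega\max_{j\in\Sigma_i}\mu_j\{\theta_\tau(\ell)\in\omega\}\ge C_\sharp m^2\beta_i.$$
Here $\omega$ runs over the dyadic intervals of length $2^{-2m}\rho_i$ in $[-\rho_i,\rho_i)$.

**Lemma 6.1.** *There is a function $T=T_{\ell,I}\ge0$, with mean at most $1$ on $I$, such that for a.e. $t\in I$:*

(a) *for all dyadic $\gamma\le\beta$ with $\gamma\le1$, the number of events at level $\gamma$ capped by $\beta$ is $\lesssim(\beta/\gamma)\log((2+T(t))/\gamma)$;*

(b) *every burst sequence has length $\lesssim n\log n+\log(1+T(t))$.*

*Proof.* (a) Given $I_j$, the test sets which can still produce a capped event lie in a set of $\mu_j$-measure at most $\beta$. So the expected number of such events from generation $j$ on is $O(\beta/\gamma)$. By (G), the count divided by $\beta/\gamma$ is exponentially integrable. Sum the exponentials over $\beta\le1$ and $\gamma$, with weights $c\gamma$.

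(b) Call a dyadic interval $\omega$ ordinary if $1\le\mathrm{dist}(0,\omega)/|\omega|\le2^{2m}$. The ordinary intervals have overlap $O(m)$. In a burst, the two intervals touching $0$ and the intervals with maximum below $2^{-2m}\beta_i$ contribute at most $4\beta_i$.

Start at a stopping time, and fix $\beta$. Consider the ordinary $\omega$ lying in some $[-\rho,\rho)$ with $\mu(\ell,\rho)\le\beta$ at that time. Sum their subsequent maxima, truncated at $\beta$, omitting those below $2^{-2m}\beta$. By the maximal inequality, this sum has expectation $O(m^2\beta)$. So it reaches $(C_\sharp m^2-4)\beta$ with probability at most $1/8$. Restarting each time this happens, we find that $S-1$ bursts with prescribed $\beta_i$ follow a given stopping time in $\Sigma_1$ with probability at most $8^{1-S}$.

During the first burst, some ordinary $\omega$ more than quadruples its measure and reaches $2^{-2m}\beta_1$. So it turns on at a dyadic level at least $2^{-2m-1}\beta_1$. The expected number of such times is at most $e^{3n\log n}$. There are at most $2^Se^{Cn\log n}$ monotone sequences $(\beta_i)$. Hence a sequence of length $S$ exists with probability $\lesssim e^{Cn\log n}4^{-S}$. Add the corresponding exponential to $T$. ∎

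### 6.2. Shallow trees

Put $N=\lfloor n/\sqrt{\log n}\rfloor$. A *shallow tree* is a finite rooted tree of intervals of slopes, of depth at most $N$, with the following property. Each interval which is not a leaf is divided into between $n$ and $2^m$ equal parts, and its children lie in distinct parts.

**Proposition 6.2.** *Fix a constant $C$, a point $y=(t,z)$, and a shallow tree. Suppose that some of the leaves $R$ are given a pair $(\ell,I)$ such that $t\in I$, $T_{\ell,I}(t)\le e^{3n\log n}$, and $\ell$ is within $C|R|$ of a line through $y$ with slope in $R$. Suppose also that*
$$\beta_R:=\sup_{I_j\subset I}\mu_j(\ell,C|R|)\ge e^{-n\log n}.$$
*Then $\sum_R\beta_R\le\Lambda^{o(1)}$.*

*Proof.* Let $b(\tau)$ be the slope of the line $\ell_{(\tau,\cdot)}$ through $y$. By (5.2), for a line $\ell$ of slope $b$,
$$\theta_\tau(\ell)=(b(\tau)-b)(1+O(\varepsilon))+O(\varepsilon|\ell(t)-z|).\tag{6.1}$$
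Take $C'\gg C$. For a node $R$ and a range of generations $\Sigma$, put
$$P(R,\Sigma)=\max_{j\in\Sigma}\mu_j\{b(\tau)\in C'R\},$$
where $C'R$ is the concentric dilate. Give each of the chosen leaves a generation at which half of its supremum is attained. Let $W(R,\Sigma)$ be the sum of $\beta_{R'}$ over the chosen leaves below $R$ whose generation lies in $\Sigma$. Put $\Gamma=W/P$. For a leaf, $\Gamma\le2$.

Cut $\Sigma$ from left to right into $\Sigma_0,\dots,\Sigma_Y$. Each piece but the last is minimal with
$$\sum_{R'\text{ child of }R}P(R',\Sigma_i)\ge C''m^2P(R,\Sigma).$$
The intervals $C'R'$ have bounded overlap, so the left side is $O(m^2P(R,\Sigma))$ for every piece. Hence there are $i$ and $R'$ with
$$\Gamma(R,\Sigma)\lesssim m^2(1+Y-i)^2\,\Gamma(R',\Sigma_i).$$
Iterate this from the root to a leaf, and let $(\ell,I)$ be the pair of that leaf. At each step, at least $Y-i-1$ complete pieces follow $\Sigma_i$. By (6.1), if $C''$ is large, each of them is a burst for $(\ell,I)$, with $\rho\in[2|R|,4|R|]$ and $\beta\approx P(R,\Sigma)$. Pieces from deeper steps come earlier and have no larger $\beta$. So all these pieces form one burst sequence, which has length $O(n\log n)$.

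By the arithmetic–geometric mean inequality, $\Gamma\le(\log n)^{O(N)}=\Lambda^{o(1)}$ at the root. Finally, $P\le1$. ∎

### 6.3. Scores and selection

For $J\subset I$ put
$$\mathsf m(\ell,I;J)=\max\Big(1,\ e^{-n\log n}\max_{J\subset J'\subset I}\frac1{|J'|}\int_{J'}T_{\ell,I}\Big).$$
Let $\mathsf m(\ell,I;t)$ be the supremum over $J\ni t$. Define
$$\mathrm{sc}(x,\rho)=\sup\Big\{\frac{\mu_{I'}(\ell,\rho)}{\mathsf m(\ell,I;I(x))}:\ |\ell-\ell_x|\le\rho,\ I(x)\subset I'\subset I\Big\}.$$
This score measures how popular the direction of $x$ has been, with a discount for an atypical past. It increases with $\rho$. For dyadic $\delta\le1/2$, put
$$\Theta_\delta=\min(\delta^{1/2},\ \delta+e^{-n\log n})\log^2(2/\delta).$$

**Lemma 6.3.** *After replacing $F$ by a subset of comparable measure, the following holds. If $x'\in F$, $\mathrm{sc}(x',\rho)\le2\delta$, $t\in I(x')$ and $W\ge\rho|I(x')|$, then*
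$$\sigma_t\{x:I(x)\supset I(x'),\ |\ell_x-\ell_{x'}|\le\rho/2,\ |\ell_x(t)-\ell_{x'}(t)|\le W\}\lesssim\Theta_\delta W.$$

*Proof.* Let $X_\delta(x)$ be the set of $\tau\in I(x)$ with
$$\mu_{I(x)}(\ell_x,|\theta_\tau(\ell_x)|)\le2\delta\,\mathsf m(\ell_x,I(x);\tau).$$
For each $\lambda\ge1$, its proportion in $I(x)$ is at most $2\delta\lambda+e^{-n\log n}/\lambda$. Hence $e_x=\sum_\delta\Theta_\delta^{-1}1_{X_\delta(x)}$ has mean $O(1)$ on $I(x)$.

Go through the generations $k$ in increasing order. Let $\Xi_k(t,\cdot)$ be the push-forward of $e_x(t)\,d\sigma_t(x)$, restricted to the points retained from earlier generations. Retain a point $x'$ with $k(x')=k$ if $M\Xi_k(x')\le1$. By the weak $(1,1)$ inequality, the discarded set has measure at most a constant times that of the retained set.

Now let $x$ belong to the set in the statement, with $k(x)<k(x')$. Then $|\theta_{\tau_{x'}}(\ell_x)|\le\rho$, and the bound on the score gives $\tau_{x'}\in X_\delta(x)$. Also $\ell_x$ passes within $2W$ of $x'$. So these $x$ have mass $O(\Theta_\delta W)$. The $x$ with $I(x)=I(x')$ have mass $\lesssim W\mu_{I(x')}(\ell_{x'},\rho)\le2\delta W$. ∎

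### 6.4. Bands

Let $\psi$ be an even real Schwartz function with $\hat\psi$ supported in $1/2\le|\xi|\le2$ and $\sum_w\hat\psi(w\xi)^2=1$. Here $w$ is dyadic, and we call it the *width*. Let $\psi_w=w^{-1}\psi(\cdot/w)$, acting in $z$. Up to a negligible error, $\Phi=\sum_w\psi_w*\psi_w*\Phi$ over a finite range of $w$, which we fix. The *contribution* of a set $\mathcal A$ of triples $(x,t,w)$ is
$$\sum_w\psi_w*\psi_w*\pi_t\big(1_{\mathcal A}(\cdot,t,w)\sigma_t\big).$$
The sum of $\psi_w*\psi_w$ over a run of consecutive widths has bounded $L^1$ norm. Write
$$r_x=w2^{k(x)}$$
for the angular resolution of $x$ at width $w$.

Fix a dyadic number below $K^{-100}\min w$. For dyadic $\delta\le1/2$, let $\rho_\delta(x)$ be the least dyadic $\rho$ above this number with $\mathrm{sc}(x,\rho)>\delta$. Let $\rho_1$ be a dyadic constant exceeding all the $\rho_\delta(x)$ and all the $K^{100}r_x$.

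Fix $\delta$, and consider $x$ with $\rho^-:=\rho_\delta(x)<\rho^+:=\rho_{2\delta}(x)$. Choose $(\ell^\flat,I^\flat,I')$ showing that $\mathrm{sc}(x,\rho^-)>\delta$. We call $(\ell^\flat,I^\flat)$ the *witness* of $x$. The generation $g(x)\le k(x)$ of $I'$ is its *birth*, and $\{|\theta_\tau(\ell^\flat)|\le\rho^-\}$ is its *core*. Let $\gamma$ be dyadic with
$$\gamma\le\delta\,\mathsf m(\ell^\flat,I^\flat;I(x))<2\gamma.$$
We say that $x$ belongs to the *band* $(\delta,\gamma)$. We have $\delta\le\gamma<1$, and
$$\mu_{I'}(\text{core})>\gamma,\qquad\mathrm{sc}(x,\rho^+/2)\le2\delta,\qquad\mu_J(\ell^\flat,\rho^+/2)\le4\gamma\quad(I(x)\subset J\subset I^\flat).\tag{6.2}$$

## 7. An $L^2$ estimate

Let $U_wf(z)$ be the mean of $f$ on $[z-w/2,z+w/2]$. Let $Y_wf(z)$ be half the difference of the means on the two halves of this interval. With $\varphi_w(z)=w^{-1}(1-|z|/w)_+$, we have
$$\|Y_wf\|_2^2=\iint(\varphi_{w/2}-\varphi_w)(z-z')f(z)f(z')\,dz\,dz'.\tag{7.1}$$
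The multiplier of $Y_1$ does not vanish on the support of $\hat\psi$. So $\psi_w*f=\tilde\psi_w*Y_wf$ with $\tilde\psi$ Schwartz.

A *piece* is a set $\{x\}\times J\times\mathcal W$, where $J\subset I(x)$ is dyadic and $\mathcal W$ is a set of widths.

**Lemma 7.1.** *Let $R$ be large. Consider disjoint pieces such that at most $N_1$ meet each $(x,t)$, and each $\mathcal W$ is a union of at most $N_1$ runs. Assume:*

(i) *for each piece, and all $t\in J$, $w\in\mathcal W$, $W\ge w$,*
$$\sigma_t\{x'':I(x'')\supset J,\ |\ell_{x''}-\ell_x|\le Rw/|J|,\ |\ell_{x''}(t)-\ell_x(t)|\le W\}\le\Theta W;$$

(ii) *there are sets $\Sigma(x,t)$ of dyadic classes of angles, with $\iint\#\Sigma\,d\sigma_t\,dt\le N_2$, having the following property. Suppose two pieces with $J'\subset J$ share a width $w$, and their lines cross over $J'$ with $\theta=|b_x-b_{x'}|\in(Rw/20|J'|,\,Rw/10|J'|]$. Then the class of $\theta$ lies in $\Sigma(x,t)$ for all $t\in J'$, or in $\Sigma(x',t)$ for all $t\in J'$.*

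*Then the contribution of the pieces is $G_1+G_2$, where*
$$\|G_1\|_1\lesssim N_1^2R^{-1/2},\qquad\|G_2\|_2^2\lesssim N_1^3\big(\Theta(1+N_2)+R^{-1/2}\Lambda^2\big).$$

*Proof.* Replace $1_J$ by a cutoff $\chi_J$ which vanishes within $R^{-1/2}|J|$ of the endpoints and has Lipschitz constant $R^{1/2}/|J|$. The difference gives $G_1$. By (7.1), $\|G_2\|_2^2$ is controlled by the integral, over pairs of pieces with $J'\subset J$, of
$$\sum_{w\in\mathcal W\cap\mathcal W'}\int\chi_J\chi_{J'}\,(\varphi_{w/2}-\varphi_w)(\ell_x(t)-\ell_{x'}(t))\,dt.$$

First take the widths with $Rw<10\theta|J'|$. These terms vanish unless the lines cross over $J'$. The kernel has mean zero, so they sum to $O(R^{-1/2}/\theta)$. By Fatou's lemma, the integral of $1/\theta$ over crossing pairs is at most $\|\Phi\|_2^2$. This gives the last term.

The remaining sum telescopes, and leaves two kinds of boundary terms.

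*Terms at an end of a run of one piece.* Fix that piece, $w$ and $t$. Partners with longer intervals have mass $O(N_1\Theta w)$, by (i). So do partners with shorter intervals, by (i) applied to a shortest one. The total is $O(N_1^3\Theta)$.

*Terms at the least $w$ with $Rw\ge10\theta|J'|$.* These are $O(1/\theta)$ and occur only in the situation of (ii). Charge each to a piece whose set $\Sigma$ contains the class of $\theta$. It suffices to show that, for a fixed piece and class, the charge is at most $CN_1\Theta$ times the measure of the union of the relevant intervals $J'$. If the fixed piece is the shorter one, this follows from (i) with $W\approx\theta|J'|$.

Suppose the fixed piece is the longer one. For dyadic $G$, let $e(G)$ be $1/\theta$ times the mass of the partners which have $J'\supset G$ and cross over $G$. If some partner has $J'\subset G$, then (i) for that partner, with $W\approx\theta|G|$, gives $e(G)\le CN_1\Theta|G|$.

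Inside each maximal partner interval, take the maximal $G$ violating this bound. No partner has $J'\subset G$. So all crossings over $G$ are counted by its parent, and they contribute at most $2CN_1\Theta|G|$. Outside these $G$, the crossings have density at most $CN_1\Theta$. ∎

Call $(x,w)$ *low* if $\delta^{1/10}\rho_\delta(x)<r_x\le(2\delta)^{1/10}\rho_{2\delta}(x)$ for some $\delta<\delta_0$. Equivalently, $r_x\le\delta_0^{1/10}\rho_{\delta_0}(x)$.

**Corollary 7.2.** *The contribution of the low pairs is negligible.*

*Proof.* Fix a band $(\delta,\gamma)$ with $\delta<\delta_0$. Use one piece for each $x$, with $J=I(x)$, and take $R=10^{-3}\delta^{-1/10}$. Lemma 6.3 gives (i) with $\Theta\lesssim R\Theta_\delta$.

In (ii) we have $\theta\gtrsim\rho^-(x),\rho^-(x')$ and $\theta\le\rho^+(x')/1000$. Put the classes comparable to $\rho^-$ into $\Sigma$. For larger $\theta$, the core of the point born later lies in three annuli of radius comparable to $\theta$ about the witness of the other point. This gives an event for that witness at level $\gamma/4$. By the bound on the score of $x'$, it is capped by $2\delta\,\mathsf m(\ell^\flat,I^\flat;t)$. Put the classes of all such events into $\Sigma$.

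The ratio $X=\mathsf m(\ell^\flat,I^\flat;t)/\mathsf m(\ell^\flat,I^\flat;I(x))$ exceeds $\lambda$ on at most a proportion $1/\lambda$ of $I(x)$. By Lemma 6.1(a),
$$\#\Sigma\lesssim\min(X,1/\delta)\,(n^2+\log(X/\delta)).$$
Hence $N_2\lesssim(n^2+\log(1/\delta))^2$. Up to logarithms, Lemma 7.1 gives $\|G_1\|_1\lesssim\delta^{1/20}$ and $\|G_2\|_2\lesssim\delta^{1/40}\Lambda$. Sum over $\gamma$ and $\delta<\delta_0$. ∎

## 8. Cells

Fix a band $(\delta,\gamma)$ with $\delta\ge\delta_0$. There are $O(n^2)$ such bands. "On" refers to level $\gamma$. When $t$ is fixed, we consider only $x$ with $t\in I(x)$. Sizes $s$ are dyadic.

### 8.1. Definitions

A square of side $s$ is *beside* $x$ if its center differs from $\ell_x$ by $50s\le|\Delta b|\le2000s$ and $|\Delta a|\le4000s$. A pair $(s,j)$ with $j\ge k(x)$ is *inner* for $x$ if
$$\mu_i(\ell_x,10^5s)\le2^{30}\gamma\quad(k(x)\le i\le j),\qquad\mathsf m(\ell_x,I(x);I_j)=1.$$
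This property is preserved when $s$ or $j$ decreases.

Put $s^+=K^{-10}\rho^+$. For $K\rho^-\le s<s^+$, take the least $j\ge k(x)$ such that some square of side $s$ beside $x$ is on at a generation in $[g(x),j]$. If $j$ exists and $(s,j)$ is inner, we call $(s,j)$ an *encounter* of $x$. We also count $(s^+,k(x))$ as an encounter.

By (6.2), $(s,k(x))$ is inner for all $s\le s^+$. So encounters with $j=k(x)$ do not depend on $t$. Each $(x,t)$ has $O(n^2)$ encounters. To see this, apply Lemma 6.1(a) to the witness when $j=k(x)$, and to $(\ell_x,I(x))$ when $j>k(x)$. A count up to generation $j$ is constant on $I_j$, so it is controlled by the mean of $T$ there.

We call $x$ *active* at $w$ if $K^{40}\rho^-\le r_x\le K^{-40}\rho^+$ and $x$ has no encounter $(s,k(x))$ with $K^{-20}\le s/r_x\le K^{20}$. A pair $(x,w)$ which is not low, and not active in any band with $\delta\ge\delta_0$, is *single*. Each $x$ is single at $\lessapprox1$ widths. We return to these pairs in §8.6.

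Let $\mathsf N(x,t)$ be one plus the number of events at levels $\gamma$ and $\gamma/4$ for $(\ell_x,I(x))$ and, if $x$ is in the band, for its witness. By Lemma 6.1(a), its mean square over $I(x)$ is $\lessapprox\delta_0^{-2}$.

Fix $\xi\in[0,1]^2$, and a dyadic $s_{\max}$ larger than $K\rho_1$ and all $|\ell_x|$. Let $Q_s(x)$ be the dyadic square of side $s$ containing $\ell_x+s\xi$. We call $x$ *tame* at $t$ if:

* $\mathsf m(\ell_x,I(x);t)=1$ and $T_{\ell^\flat,I^\flat}(t)\le e^{3n\log n}$;
* $\ell_x+s\xi$ is at least $s/K^3$ away from the grid lines of mesh $s/K$, for $s=s_{\max}$ and for every $s\ge K\rho^-$ at which a square beside $x$ is on at some generation $\ge g(x)$.

For random $\xi$, the second condition fails with probability $O(\mathsf N/K^2)$. So we can fix $\xi$ with
$$\iint_{\text{not tame}}\mathsf N\,d\sigma_t\,dt\lesssim K^{-1}.\tag{8.1}$$
Tame points have $\mathsf N\le\Lambda^C$. The bound on the score in (6.2) gives the following.

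**(M)** Let $x$ be tame, and let $x'$ be in the band with $k(x')\ge k(x)$ and $|\ell_x-\ell_{x'}|\le Ks^+(x')$. Then $(s,k(x'))$ is inner for $x$, for all $s\le s^+(x')$. Also $(s^+(x),k(x)+20)$ is inner for $x$.

Two squares of side $s$ are *neighbors* if their centers differ by $100s\le|\Delta b|\le1000s$ and $|\Delta a|\le2000s$. Let $\mathrm{last}(Q,j)$ be the last generation $\le j$ at which $Q$ is on, or $-\infty$ if there is none. The square $Q$ *stops* at $j$ if it has side $s_{\max}$, or if some neighbor $Q'$ has $\mathrm{last}(Q',j)\ge\mathrm{last}(Q,j)$. We use three immediate facts.

* If $s\ge K\rho^-$, every square of side $s$ with center within $4s$ of $\ell_x$ is on at $g(x)$. The neighbors of $Q_s(x)$ are beside $x$.
* A square which stops at $j$, but not at $j-1$, has a neighbor which turns on at $j$.
* Let $d=|b_x-b_{x'}|\ge100|\ell_x(t)-\ell_{x'}(t)|$ and $d/400\le s<d/200$. Then $Q_s(x)$ and $Q_s(x')$ are neighbors, so at every generation at least one of them stops. We call $s$ the *separating size*.

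For $x$ active at $w$, let $h(x)$ be the least $j\ge k(x)$ such that $Q_{Kw2^j}(x)$ stops at $j$. Put $s(x)=Kw2^{h(x)}$. The *cell* of $x$ consists of the interval $I_{h(x)}$ and the dyadic square of side $s(x)/K$ containing $\ell_x+s(x)\xi$. It does not change as $t$ moves in $I_{h(x)}$.

Suppose two points of a cell satisfy $|\ell_x(t)-\ell_{x'}(t)|\le w$. Then $|b_x-b_{x'}|\le400K\max(r_x,r_{x'})$, since otherwise one of them would have stopped at the separating size. Applying Lemma 6.3 to a point with shortest interval, we get
$$U_w\pi_t(\sigma_t|_{\text{cell}})\lesssim K.\tag{8.2}$$

### 8.2. Removing cells which have never been heavy

An encounter $(s,j)$ is *due* at $w$ if $Kw2^j\le s$. As $w$ decreases, more encounters become due. The due encounter of least size is the *current record*. A *record* is an encounter which is current at some dyadic $w$. A due record $(s,j)$ *stands* if no later due record has generation $\le j$.

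A due record $(s,j)$ is *triggered* at $w$ if there are $w_0\ge w$ with $Kw_02^j\le s$, $t'\in I_j$, and $W\ge w_0$, such that
$$\sigma_{t'}\{x''\in F:I(x'')\supset I_j,\ |\ell_{x''}-\ell_x|\le K^{1/2}w_02^j,\ |\ell_{x''}(t')-\ell_x(t')|\le W\}>K^{-2}W.\tag{8.3}$$
An active $x$ is a *member* of its cell if all its standing records are triggered.

**Lemma 8.1.** (a) *The set of members of a cell does not depend on $t$ in the interval of the cell.*

(b) *The contribution of the active triples which are not tame members is negligible.*

*Proof.* Whether $(s,j)$ is a record is decided by $I_j$, because a smaller encounter which becomes due no later has generation less than $j$. Whether it stands, and whether it is triggered, are also decided by $I_j$.

(a) Suppose a due encounter has generation greater than $h=h(x)$. Its size then exceeds $s(x)$, so $(s(x),h)$ is inner, and the stop produces a due encounter of size $s(x)$. Thus the current record has generation at most $h$. So do all standing records, and (a) follows.

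(b) Assign each active triple which is not a member to its earliest untriggered standing record $(s,j)$. This gives pieces with $J=I_j$ and $N_1\lessapprox1$. Hypothesis (i) of Lemma 7.1 holds with $R=K^{1/2}$ and $\Theta=K^{-2}$. In (ii), $\theta$ is much larger than both radii $\rho^-$. As before, the core of the point born later gives an event for the witness of the other, so $N_2\lessapprox\delta_0^{-1}$. Lemma 7.1 shows that these pieces are negligible.

Each $(x,t)$ is a member for $\lessapprox1$ runs of widths. So the members which are not tame are negligible in $L^1$, by (8.1). ∎

### 8.3. The number of cells

**Lemma 8.2.** *There is a function $\mathcal N(t,z)$ with $\|\mathcal N\|_1\le\Lambda^C$ such that, for every $w$, at most $\mathcal N(t,z)$ cells have a tame member with $|\ell_x(t)-z|\le w$.*

*Proof.* Fix $t$. We attach to each such member a square, its tag, which carries a definite amount of mass. We then show that each line serves few tags, and each tag serves few cells.

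Let $\mathcal S_w$ consist of the squares of side $s=Kw2^j$ lying within distance $s$ of some $\ell_{x'}$, where $x'$ is tame and active, $j\ge k(x')$, and $Q_s(x')$ stops at $j$. Let $\mathcal X$ consist of the squares of side $s$ beside a tame $x'$ of the band, where $K\rho^-(x')\le s<s^+(x')$ and $x'$ has no encounter of size $s$.

Let $x$ be as in the lemma, with current record $(s_e,j_e)$. Take $w_0$ as in (8.3), and put $s_0(x)=Kw_02^{j_e}$. Then $Kr_x\le s_0\le s_e$. There is a dyadic square $Q^0$ of side $s_0/\sqrt K$, within that distance of $\ell_x$, such that the set
$$L=\{x'':\ell_{x''}\in Q^0,\ k(x'')\le j_e\}$$
satisfies $M\pi_t(\sigma_t|_L)(z)\gtrsim K^{-3}$. The *tag* of $x$ is the smallest dyadic ancestor of $Q^0$ which has side at least $s_0$ and lies in $\mathcal S_w\cup\mathcal X$. Let $L_Q$ be the union of the sets $L$ with tag $Q$, over all $x,z,w$.

*Step 1: each $x''$ lies in $O(\mathsf N(x'',t)+\Lambda^C)$ sets $L_Q$.* Write $k''=k(x'')$.

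Consider first the tags from the families $\mathcal S_w$. Each has an associated $x'$ and a generation $j\ge k''$. If $g(x')>k''$, a neighbor of $Q_s(x')$ is on after $k''$, and this gives an event for $x''$. Among the other tags take a smallest one, with associated point $x_*$. For every tag at least four times larger, $Q_s(x')$ is on at $g(x_*)\le j$. Unless $s=s_{\max}$, one of its neighbors is therefore on at a generation $\ge g(x_*)$. This gives an event for the witness of $x_*$.

Now consider the tags in $\mathcal X$. Let $x$ give rise to the largest of them. By minimality of its tag, all the others have side less than $s_0(x)$. Take one, $Q$, of side $s\le s_0(x)/10$, with associated $x'$. Then $(s,\max(k(x'),k''))$ is inner for $x'$. Indeed, we use (M) up to generation $k(x)$, and after that the fact that $(s_e,j_e)$ is inner for $x$. Since $x'$ has no encounter of size $s$, the square $Q$ is off throughout $[g(x'),k'']$.

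If $g(x')>k''$, then $Q_s(x')$ gives an event for $x''$. Among the other tags take a smallest one, with associated point $x_*$. Every tag $Q$ at least $10^4$ times larger is on at $g(x_*)\le k''$. Hence $g(x')>g(x_*)$, and $Q_s(x')$ gives an event for the witness of $x_*$. This proves Step 1.

The first of these arguments also proves the following.

**(∗)** If $x_*$ is a tame member, the tame members with $s(x)\ge s(x_*)$ and $|\ell_x-\ell_{x_*}|\lesssim s(x_*)$ occupy at most $\Lambda^C$ cells.

Indeed, all but $O(1)$ of the sizes $s(x)$ give events for $x_*$, and each size allows $O(K^2)$ cells.

*Step 2: for fixed $z$ and $w$, the members with tag $Q$ occupy at most $\Lambda^C$ cells.*

If $s(x)\ge s_0(x)$, then $Q$ has side at most $s(x)$. These members are covered by (∗).

Suppose $s(x)<s_0(x)$. Then $(s(x),h(x))$ is not inner, since otherwise there would be a due encounter smaller than $s_e$. Hence $h(x)>k(x)+20$. Moreover, every encounter of size at least $s(x)$ has generation less than $h(x)$, and so is due. Therefore
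$$x\text{ has no encounter of size in }[s(x),s_0(x)).\tag{8.4}$$

Split these members into $O(1)$ families, in each of which the slopes differ by at most the side of $Q$. In one family let $x_1$ minimize $s(x)$. By (∗), it suffices to show that $|b_{x_1}-b_{x_2}|\le10^4s(x_1)$ for every $x_2$ in the family. Suppose not. The separating size $s$ is then larger than $s(x_1)$ and smaller than the side of $Q$. There are four cases.

1. $s\ge s_0(x_1),s_0(x_2)$. One of the two squares stops at generation $\log_2(s/Kw)$. So one of the points has a tag of side at most $s$, a contradiction.
2. $s_0(x_2)\le s<s_0(x_1)$. By (8.4), the ancestor of $Q^0(x_2)$ of side $s$ lies in $\mathcal X$. This is again a contradiction.
3. $s<s_0(x_1),s_0(x_2)$. Let $k=\max(k(x_1),k(x_2))$. By (M), $(s,k)$ is inner for both points. So $h(x_1)>k$ and $Kw2^k\le s$. The point born first then has a due encounter of size $s$, smaller than its current record. This is impossible.
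4. $s_0(x_1)\le s<s_0(x_2)$. If $s\ge s(x_2)$, argue as in case 2. Otherwise, $Q_s(x_1)$ does not stop at generation $\log_2(s/Kw)$, so $Q_s(x_2)$ does. This forces $s<Kr_{x_2}$, and so $s(x_2)>2^{20}s$. The ancestor of $Q^0(x_1)$ of side $s(x_2)$ then lies in $\mathcal S_w$ and is smaller than $Q$, a contradiction.

To finish, put $\mathcal N=\Lambda^C\sum_Q1\{M\pi_t(\sigma_t|_{L_Q})\ge cK^{-3}\}$. Use Step 1 and the weak $(1,1)$ inequality. ∎

### 8.4. The total oscillation of the cells

Call $w$ *exceptional* for $(x,t)$ if $K^{-20}\le w2^j/s\le K^{20}$ for some inner pair $(s,j)$, $j>k(x)$, such that a square of side $s$ beside $x$ turns on at $j$. By Lemma 6.1(a), there are $\lessapprox1$ exceptional widths.

**Lemma 8.3.** *Let $x,x'$ be tame and active at $w$ and $w/2$, and suppose that $w$ is exceptional for neither. If they have the same cell at $w$, and $|\ell_x(t)-\ell_{x'}(t)|\le w$, then they have the same cell at $w/2$.*

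*Proof.* Let $k=k(x)\le k'=k(x')$. We first show that $|b_x-b_{x'}|\le r_{x'}/K^5$. Suppose not, and let $s$ be the separating size. Then $s<s(x)=s(x')$, so $r_{x'}/K^6\le s<Kr_{x'}$.

Since $x'$ is active, $Q_s(x)$ is off throughout $[g(x'),k']$. Thus $Q_s(x)$ stops at $k'$. Let $j=\max(k,\log_2(s/Kw))$. By (M), and since $w$ is not exceptional, no neighbor turns on in $(j,k']$. So $Q_s(x)$ stops at $j$. If $s=Kw2^j$, this contradicts $s<s(x)$. Otherwise $j=k$, and the resulting encounter contradicts the activity of $x$.

Now pass to width $w/2$. Neither point stops at its first generation, since both are active. Nor does $x$ stop at a generation $j\in(k,k']$. For the same square did not stop at $j-1$ at width $w$, so a neighbor would turn on at $j$, and $w$ would be exceptional by (M).

If either point stops at a generation $j>k'$, tameness puts both points in the same square and the same subsquare. So their cells agree. ∎

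Put $\eta=e^{-n^2}$. For measures $\lambda_{w,c}$ carried by the cells $c$ at width $w$, define
$$D_{w,c}(t,z)=\int\frac{|Y_w\pi_t\lambda_{w,c}|^2}{U_w\pi_t\lambda_{w,c}+\eta}(z+hw)\,\frac{dh}{(1+|h|)^6},\qquad D_w=\sum_cD_{w,c}.\tag{8.5}$$

**Proposition 8.4.** (a) *If $\lambda_{w,c}$ is $\sigma_t$ restricted to the tame members of $c$, then $\|\sum_wD_w\|_{q,\infty}\lessapprox\|\Phi\|_{q,\infty}$.*

(b) *If $\lambda_{w,c}$ is $\sigma_t$ restricted to all members, times a weight in $[0,3]$ depending only on $x$ and the square of $c$, then $\|\sum_wD_w\|_1\lessapprox\delta_0^{-1}$. If we use only the members which are not tame, the bound is $\lessapprox K^{-1}$.*

*Proof.* Let $\phi(U)=\int_0^U\log(K^2/(v+\eta))\,dv$. On the range allowed by (8.2), $\phi$ is increasing, concave and subadditive, with Lipschitz constant $O(n^2)$.

Fix a translate of the dyadic grid in $z$. Let $\mathbb E_w$ denote averaging over its intervals of length $w$, and put
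$$H_w=\sum_c\phi(\mathbb E_w\pi_t\lambda_{w,c}),\qquad d_w=\sum_c\frac{|(\mathbb E_{w/2}-\mathbb E_w)\pi_t\lambda_{w,c}|^2}{\mathbb E_w\pi_t\lambda_{w,c}+\eta}.$$
Since $\phi''=-1/(U+\eta)$, replacing $\mathbb E_w$ by $\mathbb E_{w/2}$ lowers the conditional mean of $H_w$ by at least $cd_w$.

Next pass to the cells of width $w/2$. Let $\kappa_w$ be the push-forward of the tame members at $w/2$ which are new, or for which $w$ is exceptional. By Lemma 8.3, over each grid interval the remaining part of an old cell goes into a single new cell. Deleting mass and merging cells do not increase the sum. Thus
$$cd_w\le H_w-\mathbb E_wH_{w/2}+Cn^2\,\mathbb E_w\kappa_w.$$
Since $\sum_w\kappa_w\lessapprox\Phi$ and $H_w\lessapprox\mathbb E_w\Phi$, we obtain $\mathbb E_w\sum_{w'\le w}d_{w'}\lessapprox\mathbb E_w\Phi$. By (G), $\|\sum d_w\|_{q,\infty}\lessapprox\|\Phi\|_{q,\infty}$. Average over translates of the grid. The convolutions in (8.5) are then handled by duality with $M$. This proves (a).

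For (b), count $x$ as new whenever it becomes a member or its square changes. This happens $\lessapprox\mathsf N(x,t)$ times, since the stopping status of a square changes at most twice for each event of a neighbor. Integrate the same inequality, and use (8.1) for the last assertion. ∎

### 8.5. The mass near one slope

**Lemma 8.5.** *Fix $y=(t,z)$, a width $w$, an interval $R$ and $b\in R$. Put $W=\Lambda^{1/100}w$. Let $\mathcal G$ be the set of tame members with*
$$|\ell_x(t)-z|\le W,\qquad s(x)\le K^{1/2}|R|,\qquad|b_x-b|\le\min(2|R|,\ K^{-1/3}s(x)).$$
*If $\mathcal G\ne\emptyset$, then $\sigma_t(\mathcal G)\lessapprox W(\beta_R+e^{-n\log n})$ for some pair $(\ell,I)$ satisfying the hypotheses of Proposition 6.2, apart from the lower bound on $\beta_R$.*

*Proof.* Call a subset of $\mathcal G$ *tight* if $|b_x-b_{x'}|\le K^3\max(r_x,r_{x'})$ for all its pairs. We claim that a tight set has mass $\lessapprox\delta W$.

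Let $x_1$ have a longest interval in the set, and put $d=|b_x-b_{x_1}|$. The points with $d\le r_x$ have mass $O(\Theta_\delta W)$, by Lemma 6.3 applied to a shortest one.

Suppose $d>r_x$. Since $x$ is active, the square of $x_1$ at the separating size is off throughout $[g(x),k(x)]$. So $g(x_1)<g(x)$, and the core of $x$ gives an event for the witness of $x_1$. Thus $d$ lies in one of $\Lambda^C$ dyadic classes, and each class allows $O(n)$ values of $k(x)$.

For a given class and a given $k$, the mass is $O(W)$ times the $\mu_k$-measure of $O(1)$ annuli of radius about $d$ around $\ell_{x_1}$. By (6.2) for $x$, the events of these annuli up to generation $k$ are capped by $2\delta$. By Lemma 6.1(a), $\lessapprox\delta/\lambda$ of them reach measure $\lambda$, for each $\lambda\ge\delta\Lambda^{-C}$. Summing over dyadic $\lambda$ proves the claim.

The points with $|b_x-b|\le K^2r_x$ form a tight set. Group the others by the dyadic class of $|b_x-b|$. Each group is tight, since otherwise one of its points would stop at a separating size smaller than $s(x)$.

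Take $x_*$ in the innermost of these groups, or any $x_*\in\mathcal G$ if there are none. Let $(\ell,I)$ be its witness. Then $\beta_R\ge\gamma$. Let $x$ lie in a group at least $10^3$ times farther from $b$, and let $s$ separate $x$ and $x_*$. We have $K\max(r_x,r_{x_*})\le s<s(x)$, so $Q_s(x)$ does not stop at generation $\log_2(s/Kw)$. It has therefore been on after $g(x_*)$. This gives an event for $(\ell,I)$ of radius $O(|R|)$, which is capped by $\beta_R$. So there are $\lessapprox\beta_R/\gamma$ groups. Since $\delta\le\gamma$, the lemma follows. ∎

### 8.6. Single pairs

We treat the single pairs as one more band. The cell of $x$ consists of $I(x)$ and the dyadic square of side $r_x$ containing $\ell_x$. We put $h(x)=k(x)$ and $s(x)=Kr_x$, and every single $x$ is a member. In (8.5) we take $\eta=0$.

Fix $x_1$ single at $w$, a dyadic $\beta\ge e^{-n\log n}$, and $W=\Lambda^{1/100}w$. Write $\theta=|\theta_{\tau_x}(\ell_{x_1})|$. For $J\subset I(x_1)$, let $a_J$ be the supremum over $t\in J$ of the $\sigma_t$-mass of the $x$ with
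$$I(x)=J,\quad|\ell_x(t)-\ell_{x_1}(t)|\le2W,\quad\theta\le4Kw/|J|,\quad\mu_{J'}(\ell_{x_1},\theta)\le\beta\ \ (J\subset J'\subset I(x_1)).$$
We claim that $\sum_{J\subset J_0}a_J|J|\lesssim nW\beta|J_0|$. The abscissas which occur fill at most a proportion $\beta$ of $J_0$. For each abscissa and each $J$, the ordinates fill measure $O(W)$. Only $O(n)$ intervals $J$ have $\theta|J|>W$. For the others, $x$ is within $O(W)$ of $\ell_{x_1}$, and the sets $\{I(x)=J\}$ are disjoint. This proves the claim.

Call $x_1$ tame at $t$ if $T_{\ell_{x_1},I(x_1)}(t)\le e^{n\log n}$ and $\sum_{J\ni t}a_J\le n^4W\beta$ for all such $w$ and $\beta$. By (G), this fails on a proportion $O(e^{-n\log n})$ of $I(x_1)$.

Lemma 8.5 now holds for this band, with $(\ell,I)=(\ell_{x_1},I(x_1))$ for a longest $x_1\in\mathcal G$. Lemma 8.1 and (8.2) are immediate. So is Proposition 8.4, because $|Y_wf|\le U_wf$ for $f\ge0$, and each $x$ is single at $\lessapprox1$ widths. Lemma 8.2 will not be needed here, and we set $\mathcal N=0$.

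## 9. Sums of wave packets

This section does not involve the vector field. We normalize the width to $1$. A *packet* is a function
$$Z_P(t,z)=\chi_P(t)f_P(z-z_P-b_Pt).$$
Here $\hat f_P$ is supported in $1/4\le|\xi|\le4$, and $|f_P(h)|\le a_P(1+|h|)^{-10}$. The cutoff $0\le\chi_P\le1$ is supported in a dyadic interval $J_P$. It vanishes within $K^{-1/10}|J_P|$ of the endpoints and is smooth at that scale. The *weight* and the *aperture* of $P$ are
$$A_P(t,z)=a_P1_{J_P}(t)(1+|z-z_P-b_Pt|)^{-10},\qquad\alpha_P=K^{2/5}/|J_P|.$$
We consider countable families with bounded slopes and finitely many apertures. We put $Z=\sum Z_P$ and $A=\sum A_P$.

**Proposition 9.1.** *Fix $C_0$ and $\lambda>0$. Outside a set of measure $\lesssim e^{-cn\sqrt{\log n}}\lambda^{-1}\int A$, every $y$ with*
$$|Z(y)|\ge\lambda,\qquad A(y)\le n^{C_0}\lambda$$
*has the following property. There is a shallow tree with at most $n^{CN}$ leaves $R$, each with a marked slope $b_R\in R$, such that the packets satisfying*
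$$b_P\in R,\qquad\alpha_P\le|R|,\qquad|b_P-b_R|\le n^C\alpha_P$$
*for some leaf have total weight at least $\Lambda^{-o(1)}\lambda$ at $y$. The constants depend on $C_0$.*

We regard $Z_P$ at $y=(t,z)$ as the vector $h\mapsto Z_P(t,z+h)$ in $\mathcal H=L^2((1+|h|)^{-30}dh)$. Then $\|Z_P\|\lesssim A_P$. For $f$ with spectrum in $1/4\le|\xi|\le4$, we have $|f(0)|\lesssim\|f\|$ and
$$\|f(\cdot+h)-\zeta f\|\gtrsim|h|\,\|f\|\qquad(|h|\le1/10,\ \zeta\in\mathbb R).\tag{9.1}$$
The latter follows by inverting the multiplier $e^{ih\xi}-\zeta$, whose imaginary part has size $|h|$.

We use $n$-adic intervals of slopes. A packet *belongs* to such an interval $U$ if $b_P\in U$ and $\alpha_P\le|U|$. It belongs to a union of intervals of equal length if it belongs to one of them. We write $Z(U)$ and $A(U)$ for the corresponding sums. Put
$$\lambda_*=e^{-n^{1.1}}\lambda,\qquad u_0=(\log n)^{-4},\qquad C_1=C_0+10,$$
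and fix an integer $D\ge C_0+20$.

### 9.1. Two tests

Fix a packet $P_0$, with slope $b_0$, and a line of slope $b_0$. Let $y$ move on this line, with $t$ uniformly distributed in $J_{P_0}$.

Let $s_*$ be the largest power of $n$ less than $\alpha_{P_0}$. The *Whitney intervals* are the maximal $n$-adic $U$ with $\mathrm{dist}(U,b_0)\ge|U|\ge s_*$. A *shell* is the union of the Whitney intervals of one length on one side of $b_0$.

**Lemma 9.2.** *Outside a set of probability $e^{-n^2}$, for each dyadic $W\in[\lambda_*,\Lambda\lambda]$ there are numbers $\omega_S\in[0,1]$, one for each shell, such that:*

(a) *$\omega_S=1$ if $A(S)\le n^{-C}W$ and the shells from $b_0$ out to $S$ have total weight at most $W$;*

(b) *$\omega_S\sum_{P\in S}\|Z_P\|\le n^{-C_1}W$;*

(c) *$\|\sum\omega_SZ(S)\|\le n^{-C_1}W$ for every run of consecutive shells on one side.*

*Proof.* Fix $W$ and a side, and put $L=n^{2C_1+40}$. For a shell made of intervals of length $s$, take a smooth partition of unity $\phi_J$ in $t$. Here $J$ is dyadic of length $n/s$, and $\phi_J$ is supported in $3J$.

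Let $a_J$ be the supremum on $3J$ of the total weight of those packets of $S$ which do not vanish identically on $3J$. Such packets have $J_P\supset9J$. So $a_J\lesssim n^{20}A(S)$ everywhere on $9J$.

Select $J$ if $a_J\le W/L$ and, at some point of $3J\cap J_{P_0}$, the shells out to $S$ have total weight at most $W$. Let $\omega_S$ be the sum of the selected $\phi_J$. Then (a) and (b) hold. By looking at the smallest selected interval containing $t$, we see that
$$\sum_{J\ni t}a_J\lesssim n^{20}W,\qquad\sum_{J\ni t}a_J^2\lesssim n^{20}W^2/L,$$
where the sums run over selected intervals.

The function $\phi_JZ(S)$ has norm $O(a_J)$ and derivative $O(n^2a_J/|J|)$. Its packets oscillate at frequencies $\gtrsim n/|J|$, so its mean is $O_i(n^{-i}a_J)$ for every $i$. We subtract a multiple of $\phi_J$ to make the mean zero. The total error is acceptable if $i$ is large.

These functions are almost orthogonal and satisfy the Carleson condition above. So their sum has $\mathcal H$-valued BMO norm $O(n^{12}W/\sqrt L)$. Its partial sums over scales are bounded by its maximal function, plus the same quantity. The John–Nirenberg inequality gives (c) outside probability $O(e^{-cn^3})$. Now sum over $W$. ∎

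For the second test, let $\Delta$ run over the maximal dyadic intervals with $\mathrm{dist}(\Delta,b_0)\ge|\Delta|$. Let $e=e(\Delta)$ be the largest power of $n$ not exceeding $n^{6-D}|\Delta|$. We keep only those $\Delta$ with $e\ge\alpha_{P_0}$. Let $A^+(\Delta)$ be the weight of the packets with aperture at most $e$ and slope between $b_0$ and the far end of $\Delta$.

An $n$-adic interval $G\subset\Delta$ of length $e$ is *aligned* if $A^+(\Delta)\le\Lambda\lambda$ and there is a union $U\ni b_0$ of at most seven consecutive $n$-adic intervals of length $e$ such that
$$\|Z(G)\|>n^{-C_0-1}A(G),\quad\|Z(U)\|>n^{-C_0-1}A(U),\quad\Big\|\frac{Z(G)}{\|Z(G)\|}-\frac{Z(U)}{\|Z(U)\|}\Big\|\le n^{-1/4}.$$
Let $X_e$ be the sum of $A(G)/(\lambda_*+A^+(\Delta))$ over the aligned $G$ of length $e$.

**Lemma 9.3.** *Outside a set of probability $e^{-cn\sqrt{\log n}}$, we have $\sum_e\min(1,X_e/u_0)<N/2$.*

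*Proof.* Fix $\Delta$ and a dyadic time interval of length $c/|\Delta|$. On it, the weights counted in $A^+(\Delta)$ vary by bounded factors. Up to errors $O(n^{6-D})$ times the weights, $Z(U)$ is constant and $Z(G)$ is translated at a speed comparable to $|\Delta|$. By (9.1), the times at which $G$ is aligned lie in $O(1)$ dyadic subintervals of relative length about $n^{-1/4}$.

On this time interval, let $v_\Delta$ be the value of $\sum_{G\subset\Delta}A(G)/(\lambda_*+A^+(\Delta))$ at the left endpoint. Set $v_\Delta=0$ if $A^+(\Delta)>C\Lambda\lambda$ there. Then $v_\Delta\le1$, and telescoping the logarithm gives $\sum_\Delta v_\Delta\lesssim n^{1.1}$. Put $V_e=\sum_{e(\Delta)=e}v_\Delta$, so that $V_e\lesssim\log n$.

Let $\mathcal F_e$ be generated by the longest time intervals used for $e$. We have found a majorant $X'_e\ge X_e$ with
$$\mathbb E[X'_e\mid\mathcal F_e]\lesssim n^{-1/4}\,\mathbb E[V_e\mid\mathcal F_e].$$
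Both $X'_e$ and $V_e$ are $\mathcal F_{n^3e}$-measurable. Split the $e$ into three classes according to $\log_ne$ modulo $3$, and apply (F) twice in each class.

First, $\sum\mathbb E[V_e\mid\mathcal F_e]\le n^{1.2}$ outside probability $e^{-n^{1.1}}$. Second, the probability that this holds and $\sum\min(1,X'_e/u_0)\ge N/6$ is at most $(Cn^{0.95}/u_0N)^{N/6}$. This is at most $e^{-cn\sqrt{\log n}}$. ∎

Call $P_0$ *bad* at $y$ if either test fails. Since $A_{P_0}$ is constant along the line,
$$\int\sum_{P\text{ bad}}A_P\lesssim e^{-cn\sqrt{\log n}}\int A.$$
The exceptional set in Proposition 9.1 is the set where the bad packets have weight more than $\lambda/n$.

### 9.2. Proof of Proposition 9.1

Fix $y$ outside the exceptional set. We construct a random descending chain of $n$-adic intervals. After a shear, made before defining the tests, all packets belong to one such interval. The chain starts there.

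**One step.** Suppose the chain is at $R$. Put $W=A(R)$ and $\bar Z_R=Z(R)/A(R)$. The chain *fails* if $W<\lambda_*$, if $\|\bar Z_R\|<n^{-C_0-1/2}$, or if bad packets carry at least $W/10$.

Otherwise, order the packets of $R$ by slope. Among those in the middle third by weight which are not bad, choose $P_0$ of least aperture. Put $b_R=b_{P_0}$. The *coarse intervals* are the Whitney intervals of $P_0$ in $R$, together with the at most three remaining intervals of length $s_*$. The latter form the *center*.

The *children* of $R$ are of two kinds. First, there are the intervals obtained by dividing each coarse interval into $n^D$ parts. Second, each packet of $R$ which belongs to none of these is a child by itself. Such a packet satisfies $|b_P-b_R|\le n^{D+2}\alpha_P$.

Apply Lemma 9.2 with $W$ rounded up to a power of two. If a child $Q$ belongs to a shell $S$ lying entirely in $R$, put $\omega_Q=\omega_S$. Otherwise put $\omega_Q=0$. Move to $Q$ with probability
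$$p_Q=\frac{(1-\omega_Q)\|Z(Q)\|}{\kappa\|Z(R)\|},$$
where $\kappa$ is the normalizing constant. By Lemma 9.2(c), $\kappa\ge1-n^{-2}$. By Lemma 9.2(a), at most $n^C$ shells can be entered. The chain *ends* when it reaches a packet. We run it for at most $N$ steps.

**Failure is unlikely.** The probability of reaching a given $Q$ is $O(A(Q)/\lambda)$. At most $n^{CN}$ intervals can be reached. So the first and third kinds of failure have probability $o(1)$, and so does ending at a bad packet.

Put $p'_Q=A(Q)/W$. Then
$$\frac{\|\bar Z_Q\|}{\|\bar Z_R\|}=\frac{\kappa\,p_Q}{(1-\omega_Q)\,p'_Q}.\tag{9.2}$$
Hence the mean of $1/\|\bar Z\|$ grows by a factor at most $1/\kappa$ in each step. Initially $\|\bar Z\|\gtrsim n^{-C_0}$. So the second kind of failure also has probability $o(1)$.

**Most steps are regular.** Put $\epsilon=n^{-1/2}(\log n)^{-30}$ and $\epsilon_1=(\log n)^{-10}$. By (9.2), the mean increment of $\log\|\bar Z\|$ is at least
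$$\log\kappa+\sum_Qp_Q\log(p_Q/p'_Q).$$
Call the step *calm* if this quantity is at most $\epsilon$. Since $\|\bar Z\|\lesssim1$, the expected number of other steps is $O(\epsilon^{-1}\log n)$.

In a calm step, $\kappa=1+O(\epsilon)$, and Pinsker's inequality gives $\|p-p'\|_1\lesssim\sqrt\epsilon$. Pairing $\sum(1-\omega_Q)Z(Q)$ with $Z(R)$ shows that the directions of $Z(Q)$ and $Z(R)$ differ by $O(\sqrt\epsilon)$ in $L^2(p)$. Hence
$$\sum_Q\|(1-\omega_Q)Z(Q)-A(Q)\bar Z_R\|\lesssim\sqrt\epsilon\,W\|\bar Z_R\|.\tag{9.3}$$

Call $U$ *accurate* if $\|Z(U)\|>n^{-C_0-1}A(U)$ and the direction of $Z(U)$ is within $n^{-1/4}/2$ of that of $Z(R)$. There are two cases to consider.

* An $n$-adic interval between a child and its coarse interval is a union of children with a common value of $\omega$. By (9.3), the inaccurate intervals of this kind have total weight at most $\epsilon_1W$.
* Call an $n$-adic $G\subset R$ *central* if it lies in no coarse interval. Then $\mathrm{dist}(G,b_R)<|G|$. For $U=G$ or $U=7G\cap R$, Lemma 9.2(b) and (c) give $\|\sum_{Q\subset U}\omega_QZ(Q)\|\lesssim n^{-C_1}W$. By (9.3), $U$ is accurate if $A(U)\ge\epsilon_1W$.

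The sets $7G\cap R$ contain the part of $R$ within $2|G|$ of $b_R$. So the children with a central ancestor $G$ for which $A(7G\cap R)<\epsilon_1W$ have total weight at most $\epsilon_1W$.

Call a step *regular* if all of the following hold:

* it is calm, and the packet children have total weight at most $\epsilon_1W$;
* the chosen child is an interval, and its non-central ancestors are accurate;
* $7G\cap R$ is accurate for each of its central ancestors $G$.

A calm step in which the packet children weigh more than $\epsilon_1W$ ends the chain with probability at least $\epsilon_1/2$. So the expected number of irregular steps is $O(\epsilon_1N)$.

**Regular steps produce alignment.** Let $P$ belong to the child chosen in a regular step. We estimate the sum in Lemma 9.3 for $P$.

If the child lies in a shell, take as partners the packets of interval children on the other side of $b_R$, including those with slope $b_R$. If it lies in the center, take the packets of interval children which are in the middle third and are not bad. By the choice of $P_0$, the latter lie in coarse intervals longer than $n^Ds_*$.

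In both cases the partners have weight at least $W/5$. The distance from $b_P$ to a partner is at least half the length of either coarse interval involved. So the intervals of length $e(\Delta)$ around the two slopes are unions of children. Also $\Delta\subset R$, so $A^+(\Delta)\le W$. Only $O(1)$ of the partners' intervals are central. Hence, apart from weight $O(\epsilon_1W)$, the partners lie in intervals aligned for $P$.

The step therefore contributes at least $1$ to $\sum_e\min(1,X_e/u_0)$. Different steps use different $e$. If a chain makes $N/2$ regular steps, all its remaining packets are bad. So, with probability $1-o(1)$, the chain ends within $N$ steps at a packet which is not bad.

**Few steps enter light shells.** Call a shell *light* if its part in $R$ has weight less than $u_0W$. Suppose a regular step enters a light shell, and the light shells beyond it on the same side have weight at least $W/\log^2n$ in $R$. Use these as partners, omitting the nearest one. Each $e$ involves $O(1)$ shells, so this step contributes $\gtrsim\log^2n$ to the sum. If the final packet is not bad, there are $O(N/\log^2n)$ such steps.

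A calm step enters any other light shell with probability $O(1/\log^2n)$. Thus, with probability $1-o(1)$, at most $N/\log n$ steps enter light shells.

**The tree.** At each step to an interval, record whether the center was entered. If not, record the rank, by weight, of the shell among those which can be entered. This rank is at most $1/u_0$ for a shell which is not light, and always at most $n^C$. So the chains just described have at most
$$N(C/u_0)^Nn^{CN/\log n}=\Lambda^{o(1)}$$
different sequences of ranks. Fix a sequence of probability at least $\Lambda^{-o(1)}$.

For each interval $R$ visited by these chains, the next interval is one of between $n^D$ and $3n^{D+1}$ equal parts of the prescribed shell or center in $R$. These shells and centers, with the last intervals of the chains as leaves, form a shallow tree. The final packets satisfy the stated conditions. Each is reached with probability $O(A_P/\lambda)$, so their total weight is at least $\Lambda^{-o(1)}\lambda$. ∎

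## 10. Proof of the general maximal result (Theorem 5.1)

Fix a band with $\delta\ge\delta_0$, or the band of single pairs. For a cell $c$ at width $w$, let $\lambda_c$ be $\sigma_t$ restricted to its tame members. Put
$$X_c=\psi_w*\pi_t\lambda_c,\qquad X_w=\sum_cX_c,\qquad G=\sum_w\psi_w*X_w.$$
By Corollary 7.2 and Lemma 8.1, we contradict (5.1) if we show that
$$\int_E|G|\lesssim n^{-3}\Lambda|E|.\tag{10.1}$$

Write $[f]^*(z)=\sup_h|f(z+hw)|(1+|h|)^{-6}$. With $U_c=U_w\pi_t\lambda_c$, put
$$\nu_c(t,z)=\int(U_c+\eta1_{U_c>0})(z+hw)\,(1+|h|)^{-6}dh.$$
Since $\psi_w*f=\tilde\psi_w*Y_wf$, the Cauchy–Schwarz inequality gives
$$[X_c]^*\lesssim(\nu_cD_{w,c})^{1/2}.\tag{10.2}$$

Let $\Omega=\{M\Phi\le\Lambda^{100q},\ M\mathcal N\le\Lambda^{C}\}$, with $C$ so large that $|\Omega^c|\lesssim\Lambda^{-100q}$. On $\Omega$, Lemma 8.2 gives $\sum_c\nu_c\lesssim M\Phi+1$. Let $C_*$ be a large absolute constant. For dyadic $\lambda$, define
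$$\Omega_{w,\lambda}=\{y\in\Omega:\ \lambda\le|X_w|<2\lambda,\ \ \lambda^2>n^{-C_*}(M\Phi+\Lambda)D_w\}.$$

**Lemma 10.1.** $\sum_{w,\lambda}\lambda^2|\Omega_{w,\lambda}|\lesssim\Lambda^{-20q}$.

*Proof of (10.1) given Lemma 10.1.* Split each $X_w$ into three parts, and use the Littlewood–Paley inequality for each part. The part on $\bigcup_\lambda\Omega_{w,\lambda}$ is negligible, by the lemma.

For the part on $\Omega^c$, sum (7.1) over $w$. Each $(x,t)$ is a tame member for $\lessapprox1$ runs of widths, so the sum telescopes to give
$$\sum_w\|X_w\|_2^2\lessapprox\int\Phi\,M\Phi\lesssim\Lambda^2.$$
By Hölder's inequality, this part is negligible in $L^{3/2}$.

The square function of the remaining part is at most a constant times
$$n^{-C_*/2}\Big(M\Phi\sum_wD_w\Big)^{1/2}+n^{-C_*/2}\Big(\Lambda\sum_wD_w\Big)^{1/2}.$$
Split this part according to which term is larger. Estimate the first term in $L^{q,\infty}$ and the second in $L^{2q,\infty}$, using Proposition 8.4(a) and (5.1). Each contributes $\lessapprox n^{-C_*/2}\Lambda|E|$ to the integral over $E$. The implicit power of $n$ does not depend on $C_*$. So (10.1) holds when $C_*$ is large. ∎

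*Proof of Lemma 10.1.* We remove subsets of the $\Omega_{w,\lambda}$ whose total cost $\sum\lambda^2|\cdot|$ is $O(\Lambda^{-20q})$, and show that nothing remains. By (10.2), $\sum_c[X_c]^*\lessapprox\lambda$ on $\Omega_{w,\lambda}$.

**Freezing the cells.** Let $c$ have interval $I_h$. By Lemma 8.1(a), the measure $\bar\lambda_c$ of all its members does not depend on $t\in I_h$. Their slopes lie within $w2^h$ of a number $b_c$. Divide $I_h$ into $K^{1/10}$ equal intervals $J$. For $t\in J$, define
$$\tilde X_c(t,z)=\frac1{|J|}\int_J(\psi_w*\pi_{t'}\bar\lambda_c)(z-b_c(t-t'))\,dt'.$$
Let $\chi_J$ be a cutoff as in Section 9, equal to $1$ outside a proportion $O(K^{-1/10})$ of $J$. Let $\bar\nu_c$ be $\eta$ plus the weighted average of $U_w\pi_t\bar\lambda_c$. We claim that
$$\mathcal E_c:=[X_c-\tilde X_c]^*+(1-\chi_J)[\tilde X_c]^*\lesssim(\bar\nu_cD'_{w,c})^{1/2},\qquad\sum_{w,c}\|D'_{w,c}\|_1\lesssim K^{-1/10}\delta_0^{-2},\tag{10.3}$$
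for suitable $D'_{w,c}\ge0$.

The quantity $\bar\nu_c$ changes by bounded factors along lines of slope $b_c$ over $J$. There are three errors. The members which are not tame are handled by (10.2) and the last part of Proposition 8.4(b). The factor $1-\chi_J$ gains $K^{-1/10}$ in $L^1$, since $\tilde X_c$ is constant along these lines. Finally, the derivative of $\psi_w*\pi_t\bar\lambda_c$ along these lines is
$$-2^h(\psi')_w*\pi_t\Big(\frac{b_x-b_c}{w2^h}\,\bar\lambda_c\Big).$$
We have $2^h|J|=K^{-1/10}$, and the weight is a difference of two weights allowed in Proposition 8.4(b). This proves (10.3).

**Packets.** Multiply $\chi_J\tilde X_c$ by a Schwartz partition of unity in $(z-b_ct)/w$, with spectrum in $[-1/4,1/4]$. After rescaling $w$ to $1$, this writes $\chi_J\tilde X_c$ as a sum of packets with $\sum A_P\lesssim[\tilde X_c]^*$. In the original coordinates, their aperture is $K^{1/2}w2^h=s(x)/K^{1/2}$.

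In the band of single pairs, let $\mathcal P_{w,\lambda}$ consist of all packets. Here $\sum_w\int(|X_w|+A)\lessapprox1$, so we may discard $\lambda<\Lambda^{-21q}$. Also $\lambda\lesssim M\Phi\le\Lambda^{100q}$.

In the other bands, let $\mathcal P_{w,\lambda}$ consist of the packets with $\Lambda^{-C_3}\le a_P/\lambda\le\Lambda^{C_3}$, where $C_3$ is large. By (8.2) and Proposition 8.4(b),
$$\sum_{w,\lambda}\lambda^2\sum_{P\in\mathcal P_{w,\lambda}}w|J_P|\le\Lambda^C.\tag{10.4}$$
In every band, the total weight $A$ of $\mathcal P_{w,\lambda}$ satisfies $\sum_{w,\lambda}\lambda\int A\le\Lambda^C$.

We next arrange that, at the remaining points of $\Omega_{w,\lambda}$,
$$|Z|\ge\lambda/2,\qquad\sum_{c\in\mathcal C}\ \sum_{P\text{ from }c}A_P\lesssim\sum_{c\in\mathcal C}[X_c]^*+\lambda/\Lambda\quad\text{for every set of cells }\mathcal C.\tag{10.5}$$
Remove the points where $\sum_cD'_{w,c}>\Lambda^{-102q}\lambda^2$. For single pairs $\eta=0$, so $\sum\mathcal E_c\lesssim\lambda/\Lambda$, and (10.5) follows.

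In the other bands, take $C_5\gg C_4\gg C_3$. By (10.4), we may remove the points where the packets at vertical distance more than $\Lambda^{C_4}w$ have weight above $\lambda/\Lambda$. We may also remove the points with more than $\Lambda^{C_5}$ packets within that distance.

Consider the cells which have such a nearby packet, or a tame member within $\Lambda w$. There are at most $\Lambda^C\ll1/\eta$ of them, so their errors $\mathcal E_c$ sum to $O(\lambda/\Lambda)$. The cells with no tame member within $\Lambda w$ have $\sum\nu_c\lesssim\Lambda^{-4}(M\Phi+1)$, and hence $\sum[X_c]^*\le\lambda/\Lambda$.

It remains to account for the packets left out of $\mathcal P_{w,\lambda}$. The number of cells with a tame member within $\Lambda w$ is $O(\Lambda M\mathcal N)$, a bound independent of $C_3$. So their packets with $a_P<\Lambda^{-C_3}\lambda$ contribute $O(\lambda/\Lambda)$. Their packets with $a_P>\Lambda^{C_3}\lambda$ must lie at distance at least $\Lambda w$, and so contribute $O(\Lambda^{-3}\sum[\tilde X_c]^*)$. This proves (10.5).

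**The contradiction.** By (10.5), we have $A\lessapprox\lambda$, so Proposition 9.1 applies. Its exceptional sets cost at most $e^{-cn\sqrt{\log n}}\Lambda^C$ in total, and we remove them.

Suppose a point $y\in\Omega_{w,\lambda}$ remains. Let $\mathcal C$ be the set of cells of the packets given by that proposition. By (10.5), (10.2) and the definition of $\Omega_{w,\lambda}$,
$$\sum_{c\in\mathcal C}\nu_c\ge\Lambda^{-o(1)}(M\Phi+\Lambda).$$
On the other hand, the tame members of these cells which pass within $\Lambda^{1/100}w$ of $y$ lie in the sets $\mathcal G$ of Lemma 8.5, one set for each leaf. There are at most $n^{CN}\le e^{n\log n}$ leaves. Lemma 8.5 and Proposition 6.2 therefore give
$$\sum_{c\in\mathcal C}\nu_c\lesssim\Lambda^{1/100+o(1)}+\Lambda^{-1/25}M\Phi,$$
where the last term accounts for the more distant members. The two bounds are incompatible for large $\Lambda$. ∎

This proves (10.1). Hence $B$ is bounded in terms of $p$ alone, and Theorem 5.1 follows by interpolation and monotone convergence.

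## 11. A closing remark

Theorem 5.1 requires no regularity in the first variable, and its constant does not depend on $\|u\|_\infty$. If $u$ depends only on the first variable, we may dilate freely. So for every measurable $u:\mathbb R\to\mathbb R$, the operator
$$f\mapsto\sup_{\delta>0}\frac1{2\delta}\int_{-\delta}^\delta|f(x_1+t,\,x_2+tu(x_1))|\,dt$$
is bounded on $L^p(\mathbb R^2)$ for all $p>1$, with no restriction on $\delta$.

The hypothesis $p>1$ enters through (5.1), which says that $|E|$ is at least a fixed power of $1/\Lambda$. The argument gives no information at $p=1$. It also uses the plane in an essential way, through the ordering of slopes and the crossing of lines.

## References

[Ba] M. Bateman, *Single annulus $L^p$ estimates for Hilbert transforms along vector fields*, Rev. Mat. Iberoam. 29 (2013).

[BT] M. Bateman and C. Thiele, *$L^p$ estimates for the Hilbert transforms along a one-variable vector field*, Anal. PDE 6 (2013).

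[Bo] J. Bourgain, *A remark on the maximal function associated to an analytic vector field*, Analysis at Urbana I, London Math. Soc. Lecture Note Ser. 137 (1989).

[CSWW] A. Carbery, A. Seeger, S. Wainger and J. Wright, *Classes of singular integral operators along variable lines*, J. Geom. Anal. 9 (1999).

[CWW] S.-Y. A. Chang, J. M. Wilson and T. H. Wolff, *Some weighted norm inequalities concerning the Schrödinger operators*, Comment. Math. Helv. 60 (1985).

[CNSW] M. Christ, A. Nagel, E. M. Stein and S. Wainger, *Singular and maximal Radon transforms: analysis and geometry*, Ann. of Math. 150 (1999).

[CF] A. Córdoba and R. Fefferman, *A geometric proof of the strong maximal theorem*, Ann. of Math. 102 (1975).

[DGTZ] F. Di Plinio, S. Guo, C. Thiele and P. Zorin-Kranich, *Square functions for bi-Lipschitz maps and directional operators*, J. Funct. Anal. 275 (2018).

[Fe] C. Fefferman, *Pointwise convergence of Fourier series*, Ann. of Math. 98 (1973).

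[Fr] D. Freedman, *Another note on the Borel–Cantelli lemma and the strong law, with the Poisson approximation as a by-product*, Ann. Probab. 1 (1973).

[Ga] A. M. Garsia, *Martingale inequalities: seminar notes on recent progress*, Benjamin, 1973.

[LL1] M. Lacey and X. Li, *Maximal theorems for the directional Hilbert transform on the plane*, Trans. Amer. Math. Soc. 358 (2006).

[LL2] M. Lacey and X. Li, *On a conjecture of E. M. Stein on the Hilbert transform on vector fields*, Mem. Amer. Math. Soc. 205 (2010).

[NTV] F. Nazarov, S. Treil and A. Volberg, *The $Tb$-theorem on non-homogeneous spaces*, Acta Math. 190 (2003).

[OA] OpenAI, *A uniform Hilbert transform estimate for Lipschitz directions*, preprint, September 2026, github.com/openai/math.

[SS] E. M. Stein and B. Street, *Multi-parameter singular Radon transforms III: real analytic surfaces*, Adv. Math. 229 (2012).

[St] J.-O. Strömberg, *Maximal functions associated to rectangles with uniformly distributed directions*, Ann. of Math. 107 (1978).

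[Zh] L. Zhang, *A unified geometric perspective on Zygmund's maximal function conjecture and related questions for the Stein Hilbert transform*, arXiv:2605.04394.

MSC2020: Primary 42B25; Secondary 42B20, 60G42.

Keywords: Zygmund conjecture, maximal Radon transforms, Lipschitz vector fields, differentiation of integrals, Littlewood–Paley theory, martingales.
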